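\documentclass[aip,jmp,amsmath,amssymb,preprint]{revtex4-1}

\newcommand{\D}{\mathcal{D}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\supp}{\mathrm{supp}\,}

\begin{document}

\title{Integrable systems with finite-range potentials in the plane. Integrals of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A classical or quantum particle in the Euclidean plane, moving in a smooth real potential with compact support, is studied. We find all potentials for which there is an additional integral of motion, polynomial in the momenta and of any order. No assumption is made on the sign of the potential or on the shape of its support. The potentials are either central or of the form $R(r_1+r_2)/(r_1r_2)$, where $r_1$ and $r_2$ are the distances to two fixed points. Every integral is a polynomial in the Hamiltonian and one integral of order one or two. The classical and quantum lists coincide.
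\end{abstract}

\keywords{Integrability, higher-order integrals of motion, X-ray transform, billiards}
\maketitle

\section{INTRODUCTION}

In this article we determine all classical and quantum Hamiltonians in the Euclidean plane that have a potential of finite range and possess an additional integral of motion $Y$. The order of $Y$ is arbitrary, and separation of variables is not assumed.

The Hamiltonian is
\begin{equation}
H \ = \ \tfrac12\,(p_x^2+p_y^2) \ + \ V(q)\ , \qquad q=(x,y)\ ,
\label{H}
\end{equation}
with $p=-i\hbar\,\partial_q$ in quantum mechanics. By a \emph{finite-range} potential we mean a real function $V\in C^\infty(\mathbb R^2)$ with compact support, not identically zero. A classical integral of order $N$ is a polynomial of degree $N$ in $p$, with coefficients smooth on $\mathbb R^2$, that Poisson commutes with $H$. A quantum integral is a differential operator of order $N$ with smooth coefficients that commutes with $H$, for one fixed $\hbar\neq0$. Polynomials in $H$ are called \emph{trivial} integrals.

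The case $N\le2$ has long been understood. A nontrivial integral of this order exists exactly when the potential separates in Cartesian, polar, parabolic or elliptic coordinates \cite{Darboux,WSUF}. The search for integrals with $N\geq3$ goes back to Drach \cite{Drach} and is reviewed in Refs.~\onlinecite{Hietarinta,MPW}. It has produced nonseparable integrable potentials, such as those of Toda and Holt. It has also produced quantum integrals that have no classical counterpart for the same potential \cite{HietarintaQ}.

The determining equations are available for every $N$ \cite{PW}, but they are nonlinear and their general solution is unknown. For periodic potentials it has been conjectured that nothing new appears beyond $N=2$; see Ref.~\onlinecite{BMMT} for the conjecture and for results at low orders. Here we settle the corresponding question for an isolated scatterer of finite range. We show that the only integrable potentials are
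\begin{equation}
V \ = \ \frac{R(r_1+r_2)}{r_1\,r_2}\ ,
\label{V}
\end{equation}
where $r_1$, $r_2$ are the distances from $q$ to two fixed points, which may coincide.

The closest earlier results valid for all orders concern hard walls. Bolotin \cite{Bolotin} conjectured that a curved billiard wall compatible with a polynomial integral must be a conic. Building on work of Bialy and Mironov \cite{BM}, Glutsyuk \cite{Glutsyuk} proved this conjecture, and we shall use his theorem. It is also known that steep repulsive potentials with regular level curves approximate billiards \cite{RRT}.

A general finite-range potential, however, need not resemble a wall. Its support may be irregular and it may change sign infinitely often near the edge. In the quantum case $\hbar$ is fixed, so there is no classical limit to appeal to. Most of our work consists in showing that the determining equations themselves force a wall structure near the edge of the support.

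In Section~\ref{det} we derive compatibility conditions in terms of integrals of $V$ along straight lines. In Section~\ref{edge} we solve the linear condition near the edge of the support. In Section~\ref{refl} we deduce a reflection symmetry, and in Section~\ref{pot} we obtain the potentials and their integrals. The results are stated as theorems in Section~\ref{concl}. A local inversion formula is proved in the Appendix.

\section{DETERMINING EQUATIONS FOR AN INTEGRAL OF ORDER $N$}
\label{det}

\subsection{Commutator $[H,Y]$}

We identify a differential operator with its Weyl symbol and put
\begin{equation}
\D \ = \ p\cdot\partial_q\ ,\qquad
\Lambda_k(A,B) \ = \sum_{|\alpha|+|\beta|=k}\frac{(-1)^{|\beta|}}{\alpha!\,\beta!}\,
(\partial_q^\alpha\partial_p^\beta A)\,(\partial_p^\alpha\partial_q^\beta B)\ .
\end{equation}
Thus $\Lambda_1(A,B)=\{A,B\}$ is the Poisson bracket. By Moyal's formula, $[H,Y]=0$ is equivalent to
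\begin{equation}
\D\,Y \ = \ \sum_{n\ge0}\Big(-\frac{\hbar^2}{4}\Big)^{n}\Lambda_{2n+1}(V,Y)\ .
\label{Moyal}
\end{equation}
The classical condition is (\ref{Moyal}) with $\hbar=0$. The real and imaginary parts of a solution are again solutions, and so are its even and odd parts in $p$. We may therefore take
\[
Y \ = \ Y_0+Y_1+Y_2+\ldots\ ,
\]
where $Y_j$ is real and homogeneous of degree $N-2j$ in $p$, and $Y_j=0$ for $2j>N$. The determining equations are $\D\,Y_0=0$ and
\begin{equation}
\D\,Y_{j+1} \ = \ \sum_{n=0}^{j}\Big(-\frac{\hbar^2}{4}\Big)^{n}\Lambda_{2n+1}(V,Y_{j-n})\ ,\qquad j\geq0\ .
\label{deteq}
\end{equation}

On a connected open set, a polynomial in $p$ annihilated by $\D$ is a polynomial in $p_x$, $p_y$ and $L=xp_y-yp_x$ with constant coefficients \cite{Thompson,PW}. Let $\Omega$ be the convex hull of $\supp V$. Its exterior is connected, so
\begin{equation}
Y_j \ = \ K_j(p_x,p_y,L)\qquad\text{outside }\Omega\ ,
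\end{equation}
where $K_j$ is a homogeneous polynomial of degree $N-2j$. The leading term $Y_0$ equals $K\equiv K_0$ everywhere.

If a nontrivial integral exists, take one of minimal order. Its leading term is not a constant multiple of $|p|^N$, since otherwise we could lower the order by subtracting a multiple of $H^{N/2}$. The same is then true of its real or its imaginary part. From now on we assume that $K$ is not a constant multiple of $|p|^N$.

\subsection{Linear compatibility condition}

Oriented straight lines form a cylinder $\Z$ with coordinates $(\theta,L)$, where $p=(\cos\theta,\sin\theta)$. A function that is homogeneous in $p$ and annihilated by $\D$ will be identified with its restriction to $\Z$. For two such functions
\[
\{A,B\} \ = \ A_\theta\,B_L-A_L\,B_\theta\ .
\]
In particular, two smooth functions on $\Z$ that commute with the same nonconstant analytic function commute with each other. On $\Z$ the term $K$ is a nonconstant polynomial in $L$, $\cos\theta$ and $\sin\theta$.

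For $p\ne0$ we introduce
\begin{equation}
G(q,p)=\int_{-\infty}^{\infty}V(q+tp)\,dt\ ,\qquad
W(q,p)=\int_{-\infty}^{0}V(q+tp)\,dt\ .
\end{equation}
The function $G$ is the X-ray transform of $V$, and $\D\,W=V$. The free flow $(q,p)\mapsto(q+tp,p)$ is linear and symplectic, so it preserves each $\Lambda_k$. It also preserves $K_j$. Hence
\begin{equation}
\int_{-\infty}^{\infty}\Lambda_k(V,K_j)(q+tp,p)\,dt \ = \ \Lambda_k(G,K_j)\ .
\label{inv}
\end{equation}

The function $Y_{j+1}$ takes the same value $K_{j+1}$ at both ends of a line. Therefore the right hand side of (\ref{deteq}) has zero integral along every line. For $j=0$ this gives
\begin{equation}
\{G,K\} \ = \ 0\ .
\label{LCC}
\end{equation}
This is the linear compatibility condition \cite{Hietarinta,PW}, written on the space of lines. It does not involve $\hbar$.

\subsection{Nonlinear compatibility conditions}

For $j=1$ we need the exact condition. Integrating the $j=0$ equation from $t=-\infty$ gives $Y_1=K_1+\{W,K\}$. By the Jacobi identity,
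\[
2\,\{V,\{W,K\}\} \ = \ \D\,\{W,\{W,K\}\}+\{\{V,W\},K\}\ .
\]
The function $\{W,\{W,K\}\}$ vanishes at both ends of a line, because $W=0$ near one end, $W=G$ near the other, and (\ref{LCC}) holds. Integration of (\ref{deteq}) with $j=1$ thus yields
\begin{equation}
\{J,K\} \ = \ -2\,\{G,K_1\}+\frac{\hbar^2}{2}\,\Lambda_3(G,K)\ ,\qquad
J=\int_{-\infty}^{\infty}\{V,W\}(q+tp,p)\,dt\ .
\label{NCC}
\end{equation}
Put $v(t)=\int_{-\infty}^t\nabla V(q+t'p)\,dt'$. Along the line we have $\partial_pW=-\int_{-\infty}^t v\,dt'$ and $v(+\infty)=\partial_qG$. An integration by parts shows that
\begin{equation}
J \ = \ \int_{-\infty}^{\infty}|v(t)|^2\,dt\qquad\text{on every line where }\partial_qG=0\ .
\label{pos}
\end{equation}

For general $j$ an estimate will be enough. Let $\|V\|_\ell$ be the maximum, over the line $\ell$, of the absolute values of all derivatives of $V$ of order at most $2N$, including order zero. The difference $Y_{j+1}-K_{j+1}$ is the integral of the right hand side of (\ref{deteq}) over the backward half-line. Differentiate this integral with respect to $p$ at most $N$ times, and evaluate it at a point of $\ell\cap\Omega$ with $p$ the unit direction of $\ell$. Every term contains a derivative of $V$ evaluated on $\ell$, so the result is $O(\|V\|_\ell)$. Now write $Y_{j-n}=K_{j-n}+(Y_{j-n}-K_{j-n})$ in (\ref{deteq}) and integrate along $\ell$. Using (\ref{inv}) we obtain
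\begin{equation}
\bigg|\sum_{n=0}^{j}\Big(-\frac{\hbar^2}{4}\Big)^{n}\Lambda_{2n+1}(G,K_{j-n})\bigg| \ \le\ C\,\|V\|_\ell^{\,2}\ .
\label{est}
\end{equation}
Here and below $C$ denotes a positive constant that may change from line to line.

\section{THE POTENTIAL NEAR THE EDGE OF ITS SUPPORT}
\label{edge}

\subsection{Supporting lines of $\Omega$}

Let $h(\theta)=\max_{q\in\Omega}(x\sin\theta-y\cos\theta)$. Lines with $L>h(\theta)$ miss $\Omega$, and those with $L=h(\theta)$ support it. Every supporting line belongs to $\supp G$. This is the local support theorem for the X-ray transform \cite{Strichartz,BQ}, and it is also proved in the Appendix. Thus the curve $L=h(\theta)$ lies in the boundary of $\supp G$.

Near a point where $dK\neq0$, equation (\ref{LCC}) says that $G$ is a function of $K$. There the boundary of $\supp G$ is the preimage under $K$ of a nowhere dense set, so $K$ is locally constant along our curve. Moreover, $K$ has finitely many critical values. The continuous function $K(\theta,h(\theta))$ therefore takes at most countably many values, and so it equals a constant $\kappa$.

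It follows that $h(\theta)$ is a root of a nonzero polynomial in $L$ whose coefficients are trigonometric polynomials. Hence $h$ is analytic on some open interval $I$. By convexity $h+h''\geq0$ on $I$, and there are two cases.

\bigskip
\textbf{Case I. $h+h''\equiv0$ on $I$}
\medskip

All supporting lines with $\theta\in I$ pass through one point, which we take as the origin. Then $h=0$ on $I$, and on all of $\Z$
\[
K-\kappa \ = \ \psi(\theta)\,L^m+O(L^{m+1})\ ,\qquad m\geq1\ ,
\]
where $\psi$ is a nonzero trigonometric polynomial.

We claim that $G$ vanishes to infinite order on the whole circle $L=0$. If not, then $G=w(\theta)L^k+O(L^{k+1})$ for some $k\geq0$ and some smooth $w\not\equiv0$. We have $w=0$ on $I$, since $G=0$ for $\theta\in I$ and $L>0$. The lowest order term of (\ref{LCC}) gives $m\,w'\psi=k\,w\,\psi'$. Hence $w^m$ is a constant multiple of $\psi^k$ on each interval between zeros of $\psi$. If the constant vanishes on one interval, then $w$ has zeros of infinite order at its endpoints. The zeros of $\psi$ have finite order, so the constant also vanishes on the adjacent intervals. Starting from $I$ we find $w\equiv0$, a contradiction.

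By the claim, the right hand side of (\ref{NCC}) vanishes to infinite order at $L=0$. The coefficient of $L^{m-1}$ on the left hand side is $m\,\psi\,J_\theta(\theta,0)$. Thus $J$ is constant on the circle $L=0$. The constant is zero, because $J=0$ on supporting lines. By (\ref{pos}), $\nabla V$ vanishes on every line through the origin. Hence $V\equiv0$, and Case I cannot occur.

\bigskip
\textbf{Case II. $h+h''>0$ on a subinterval of $I$}
\medskip

The boundary of $\Omega$ now contains an analytic arc $\gamma$ of positive curvature, and each tangent of $\gamma$ meets $\Omega$ in a single point. After shortening $\gamma$ we have
\[
K-\kappa \ = \ (h(\theta)-L)^m\,\psi(\theta,L)
\]
near these tangents, with $\psi$ analytic and nowhere zero. Put $\sigma=(h-L)\,|\psi|^{1/m}$, so that $K-\kappa=\pm\sigma^m$.

Fix a point $q_0\in\gamma$ with tangent $\ell_0$. Near $\ell_0$ the functions $(\theta,\sigma)$ are analytic coordinates on $\Z$, and (\ref{LCC}) implies
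\begin{equation}
G \ = \ g(\sigma)\ .
\label{g}
\end{equation}
The function $g$ is smooth and vanishes for $\sigma\le0$. We set
\[
\mu(\sigma) \ = \ \max_{0\le s\le\sigma}|g(s)|\ .
\]
Since $\ell_0\in\supp G$, we have $\mu(\sigma)>0$ for $\sigma>0$. As $\sigma\to0$, $\mu$ tends to zero faster than any power of $\sigma$.

\subsection{General form of the potential near $\gamma$}

In the Appendix we invert (\ref{g}). The result is that near $q_0$
\begin{equation}
V(q) \ = \ A(q)\,f(\rho(q))+\int_0^{\rho(q)}B(q,s)\,f(s)\,ds\ ,\qquad
f(\rho)=\int_{-\infty}^{\rho}\frac{g'(s)\,ds}{\sqrt{\rho-s}}\ .
\label{Volterra}
\end{equation}
The functions $A$, $B$ and $\rho$ are analytic, with $A>0$ and $\nabla\rho\neq0$. The function $\rho$ vanishes on $\gamma$ and is positive inside $\Omega$. Moreover, $\rho\le\sigma(\ell)$ on $\ell\cap\Omega$ for every line $\ell$ close to $\ell_0$. The function $f$ is smooth, vanishes for $\rho\leq0$, and does not vanish identically on any interval $[0,\delta]$.

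It follows from (\ref{Volterra}) that $\|V\|_\ell$ is bounded by a constant times the supremum, over $(-\infty,\sigma(\ell)]$, of the derivatives of $g$ of order at most $2N+1$. On this half-line we apply the Landau--Kolmogorov inequality
\[
\sup|g^{(k)}| \ \le\ C\,(\sup|g|)^{3/4}\,(\sup|g^{(4k)}|)^{1/4}\ .
\]
It gives $\|V\|_\ell\le C\mu^{3/4}$. Thus for lines near $\ell_0$ with $\sigma>0$, the estimate (\ref{est}) becomes
\begin{equation}
\bigg|\sum_{n=0}^{j}\Big(-\frac{\hbar^2}{4}\Big)^{n}\Lambda_{2n+1}(G,K_{j-n})\bigg| \ \le\ C\,\mu(\sigma)^{3/2}\ .
\label{est2}
\end{equation}

\section{REFLECTION SYMMETRY}
\label{refl}

We now show that there is a homogeneous polynomial $K_*(p_x,p_y,L)$, nonconstant on $\Z$, such that
\begin{equation}
\{K_*,K\}=0\ ,\qquad K_*(q,p)=K_*\big(q,\;p-2(p\cdot\nu)\,\nu\big)\quad\text{for }q\in\gamma\text{ near }q_0\ ,
\label{mirror}
\end{equation}
where $\nu$ is the unit normal to $\gamma$ at $q$. The quantum and classical arguments are different.

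\subsection{Case $\hbar\neq0$}

Here we take $K_*=K$. Extend $\sigma$ to phase space as a function of degree $0$ in $p$, so that $G=g(\sigma)/|p|$. For fixed $\theta$, the sum in (\ref{est2}) is a linear ordinary differential expression in $g$ with smooth coefficients, of order at most $k=2j+1$. The derivative $g^{(k)}$ occurs only in the term $n=j$.

To compute its coefficient at $\sigma=0$, take $q\in\gamma$ and let $p$ be the unit tangent at $q$. All lines through $q$ have $\sigma\geq0$, so $\partial_p\sigma=0$ at $(q,p)$. Also, $\partial_q\sigma$ is a nonzero multiple of $\nu$. The coefficient is therefore a nonzero multiple of
\begin{equation}
(\nu\cdot\partial_p)^{k}K(q,p)\ .
\label{odd}
\end{equation}

Suppose that (\ref{odd}) is not zero. Then (\ref{est2}) gives, for small $\sigma>0$,
\[
|g^{(k)}(\sigma)| \ \le\ C\,\Big(\mu(\sigma)+\sum_{i<k}|g^{(i)}(\sigma)|\Big)
\ \le\ C\,\sigma\,\max_{[0,\sigma]}|g^{(k)}|\ .
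\]
The last step uses the vanishing of all derivatives of $g$ at $0$. This inequality forces $g=0$ near $0$, which contradicts $\mu>0$.

Hence (\ref{odd}) vanishes for every odd $k$. Since $K$ is homogeneous in $p$, it is even in $p\cdot\nu$, and (\ref{mirror}) holds.

\subsection{Case $\hbar=0$}

The estimate (\ref{est2}) now reads
\[
|g'(\sigma)\,\{\sigma,K_j\}| \ \le\ C\,\mu(\sigma)^{3/2}\ .
\]
Suppose that the analytic function $\{\sigma,K_j\}$ is not identically zero. For a suitable $\theta$ its absolute value then exceeds a power of $\sigma$ for all small $\sigma>0$. Since $\mu^{1/2}$ decreases faster than any power, $|g'|\le\mu$ for small $\sigma$. Integration gives $\mu(\sigma)\le\sigma\mu(\sigma)$, a contradiction. Thus $\{\sigma,K_j\}=0$, and by analyticity
\begin{equation}
\{K,K_j\} \ = \ 0\qquad\text{on }\Z\text{, for all }j\ .
\end{equation}
Let $j_*$ be the largest index for which $K_j$ is nonconstant on $\Z$, and put $K_*=K_{j_*}$. We shall obtain the second property in (\ref{mirror}) by scattering slow particles off $\gamma$.

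Choose numbers $\rho_k>0$ tending to zero such that
\[
m_k \ \equiv\ |f(\rho_k)| \ = \ \max_{[0,\rho_k]}|f| \ >\ 0\ .
\]
Passing to a subsequence, we may assume that all $f(\rho_k)$ have the same sign. The classical equations (\ref{deteq}) are invariant under $V\to-V$, $Y_j\to(-1)^jY_j$, and this does not affect (\ref{mirror}). We may therefore assume that the sign is positive.

Let $S_k$ be the part of the strip $0\le\rho\le\rho_k$ inside a fixed small disc around $q_0$. Let $\tau$ be a smooth unit vector field tangent to the level curves of $\rho$. By (\ref{Volterra}), the potentials $V_k=V/m_k$ satisfy, for large $k$,
\begin{equation}
|V_k|+|\tau\cdot\nabla V_k|\le C\quad\text{in }S_k\ ,\qquad V_k>E\quad\text{on }\rho=\rho_k\ ,
\label{wall}
\end{equation}
where $C$ and $E>0$ do not depend on $k$. Consider trajectories of the Hamiltonian $\frac12|p|^2+V_k$ that have energy $E$ and enter $S_k$ across $\gamma$. They conserve $\sum_jm_k^{-j}Y_j$.

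We first show, by the usual mean free time argument, that most of them leave $S_k$ quickly. The invariant Liouville measure on the energy level is $dx\,dy\,d\theta$, so the volume lying over $S_k$ is $O(\rho_k)$. Trajectory segments between entry and first exit are disjoint. If a set of entry data has flux $\Phi$ and its trajectories stay in $S_k$ for a time $T$, they fill a volume $\Phi\,T$. Hence the entry data whose trajectories stay longer than $\rho_k^{1/2}$ have flux $O(\rho_k^{1/2})$. The flux measure on $\gamma$ is $|p\cdot\nu|\,dl\,d\theta$, with $dl$ the arc length, and it does not depend on $k$.

Now fix $(q,p)$, with $q\in\gamma$ inside the disc, $|p|^2=2E$ and $p$ pointing into $\Omega$. By the preceding bound there are entry data $(q_k,p_k)\to(q,p)$ whose trajectories leave $S_k$ within the time $\rho_k^{1/2}$. By (\ref{wall}) their speed is bounded and they cannot reach $\rho=\rho_k$. They therefore leave across $\gamma$, with data $(q_k',p_k')$ such that $q_k'\to q$.

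By (\ref{wall}) the time derivative of $\tau\cdot p$ is bounded, so the change in $\tau\cdot p$ tends to zero. In addition $|p_k'|=|p_k|$, because $V=0$ on $\gamma$. Consequently
\[
p_k' \ \longrightarrow\ p-2(p\cdot\nu)\,\nu\ .
\]
On $\gamma$ we have $Y_j=K_j$. The terms with $j>j_*$ depend only on $|p|$ and cancel from the conservation law, which becomes
\[
\sum_{j\le j_*}m_k^{\,j_*-j}\,\big[K_j(q_k',p_k')-K_j(q_k,p_k)\big] \ = \ 0\ .
\]
Since $m_k\to0$, the limit $k\to\infty$ gives (\ref{mirror}).

\section{INTEGRABLE POTENTIALS AND THEIR INTEGRALS}
\label{pot}

\subsection{Existence of a second-order integral}

Regard $(p_x:p_y:L)$ as homogeneous coordinates on $\mathbb{CP}^2$, and let $\mathcal I$ be the pair of lines $p_x^2+p_y^2=0$. We use the following theorem of Glutsyuk \cite{Glutsyuk} on rationally integrable angular billiards.

\begin{quote}
Let $\Gamma\subset\mathbb{CP}^2$ be an irreducible algebraic curve other than a line. Suppose that there is a nonconstant rational function, with poles only in $\mathcal I$, that has the following property. For $P\in\Gamma\setminus\mathcal I$, its restriction to the tangent line at $P$ is invariant under the projective involution that fixes $P$ and exchanges the two points where this tangent meets $\mathcal I$. Then $\Gamma$ is a conic.
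\end{quote}

The tangents of $\gamma$ lie on the algebraic curve $K^2=\kappa^2|p|^{2N}$. Their Zariski closure $\Gamma$ is irreducible, and it is not a line because $\gamma$ is curved. A tangent line of $\Gamma$ is the pencil of lines through the corresponding point of $\gamma$. The involution in the theorem is the reflection of this pencil in $\gamma$.

If $K_*$ has degree $d$, then by (\ref{mirror}) the function $K_*^2/(p_x^2+p_y^2)^d$ has the required property along a real arc of $\Gamma$. It therefore has it along all of $\Gamma$. We conclude that $\gamma$ is an arc of a conic.

After a Euclidean motion, this conic either has foci $(\pm c,0)$ with $c\geq0$, or is a parabola with focus at the origin and axis along the $x$-axis. Reflection in it preserves, respectively,
\begin{equation}
Q \ = \ L^2+c^2p_x^2\qquad\text{or}\qquad Q \ = \ L\,p_y\ .
\label{Q}
\end{equation}

Suppose that $\{K_*,Q\}\not\equiv0$. By B\'ezout's theorem there is then an integer $n_0$ such that, for a dense set of lines, at most $n_0$ lines share the same values of $K_*$ and $Q$. However, every chord of $\gamma$ sufficiently close to $\ell_0$ undergoes more than $n_0$ successive reflections in $\gamma$. The resulting lines are distinct and have equal values of $K_*$ and $Q$. This contradiction shows that $\{K_*,Q\}=0$. Together with (\ref{mirror}) it gives $\{K,Q\}=0$, and then (\ref{LCC}) gives
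\begin{equation}
\{G,Q\} \ = \ 0\qquad\text{on all of }\Z\ .
\label{GQ}
\end{equation}

Write $Q=p\cdot M(q)\,p$ with $M$ a symmetric matrix. Then $\{V,Q\}=\omega\cdot p$, where $\omega=2M\nabla V$ has compact support. By (\ref{inv}) and (\ref{GQ}), the integral of $\omega\cdot dq$ over every line vanishes. By the Fourier slice theorem $\hat\omega(\xi)$ is parallel to $\xi$, so $\omega$ is curl free. Thus
\begin{equation}
\nabla U \ = \ 2M\,\nabla V
\label{BD}
\end{equation}
for a smooth function $U$ that vanishes outside $\Omega$. Equation (\ref{BD}) says precisely that $X=Q+U$ solves (\ref{Moyal}). This holds for every $\hbar$, since $X$ is quadratic in $p$.

\subsection{Form of the potential}

For the two cases in (\ref{Q}) the eigenvalues of $M$ are
\[
\lambda_\pm \ = \ \tfrac14\,(r_1\pm r_2)^2\qquad\text{and}\qquad\lambda_\pm \ = \ \tfrac12\,(x\pm|q|)\ ,
\]
where $r_1$, $r_2$ are the distances to the foci. The integral curves of the two eigenvector fields are the confocal conics (circles and rays if $c=0$), and each eigenvalue is constant along its own curves. By (\ref{BD}), $U-2\lambda_\pm V$ is constant along the curves that belong to $\lambda_\pm$. On unbounded curves this constant is zero.

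In the parabolic case both families are unbounded. Then $(\lambda_+-\lambda_-)V=0$, so $V\equiv0$, which is excluded.

In the remaining case the curves of $\lambda_-$ are hyperbolas or rays, so $U=2\lambda_-V$. It follows that $(\lambda_+-\lambda_-)V=r_1r_2V$ is constant on the ellipses $r_1+r_2=\mathrm{const}$. This is (\ref{V}), and the integral is
\begin{equation}
X \ = \ L^2+c^2p_x^2+\tfrac12\,(r_1-r_2)^2\,V\ .
\label{X}
\end{equation}

Conversely, if a function of the form (\ref{V}) is smooth, the same computation verifies (\ref{BD}) for $U=2\lambda_-V$. So $X$ is an integral. For instance, any nonzero real $R\in C_c^\infty((2c,\infty))$ gives an integrable finite-range potential.

\subsection{The algebra of integrals}

Let $V$ be a finite-range potential of the form (\ref{V}), and let $K$ be the leading term of any real integral of order $N$. Both $K$ and $Q$ commute with $G$. On an open set we have $dG\neq0$, so $\{K,Q\}=0$ there, and hence everywhere. On $\Z$ the function $K$ has degree at most $N$ in $L$, and $K(\theta+\pi,-L)=(-1)^NK(\theta,L)$.

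If $c=0$, then $K$ does not depend on $\theta$. It is therefore a polynomial in $L$ and $|p|^2$. In this case $V$ is central and $L$ is an integral.

If $c>0$, then $Q=L^2+c^2\cos^2\theta$ on $\Z$. We can write
\[
K \ = \ a(Q,\theta)+L\,b(Q,\theta)\ ,
\]
with $a$ and $b$ polynomial in $Q$, $\cos\theta$ and $\sin\theta$. For fixed $Q>c^2$, the function $K$ is constant on each of the two curves $L=\pm(Q-c^2\cos^2\theta)^{1/2}$. Hence both $a$ and $b^2\,(Q-c^2\cos^2\theta)$ are independent of $\theta$. The second condition forces $b=0$. Thus $N$ is even and $K$ is a polynomial in $Q$ and $|p|^2$.

In both cases, subtracting the corresponding polynomial in $H$ and $L$, or in $H$ and $X$, lowers the order of the integral. By induction on the order, every integral is such a polynomial.

\subsection{Axially symmetric potentials in three dimensions}

Let $V\in C_c^\infty(\mathbb R^3)$ be real, nonzero and invariant under rotations about the $z$-axis. Suppose that the classical system has a polynomial integral $Y$ that commutes with $L_z$ and is not a polynomial in $H$ and $L_z$. Take $Y$ of minimal order. Its restriction to $y=p_y=0$ is an integral for the planar potential $V(x,0,z)$.

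Assume that this restriction is a polynomial $P(H)$. By rotational invariance $Y-P(H)$ vanishes wherever $L_z=0$. We claim that it is divisible by $L_z$, with a quotient that has smooth coefficients.

To see this, consider a part of $Y-P(H)$ that is homogeneous in $p_z$ and homogeneous of degree $d$ in $(p_x,p_y)$. It vanishes whenever $(p_x,p_y)$ is parallel to $(x,y)$, so it is zero if $d=0$. If $d>0$, its coefficient of $p_x^d$ vanishes at $y=0$ and so equals $y\,u$ with $u$ smooth. Adding $u\,p_x^{d-1}L_z$ leaves $p_y$ times a form of degree $d-1$ with the same vanishing property. The claim follows by induction on $d$.

The quotient $(Y-P(H))/L_z$ contradicts the minimality of $Y$. Hence the restriction is nontrivial, and $V(x,0,z)$ has the form (\ref{V}). The two foci are those of the ellipse that bounds $\Omega$, so the pair is invariant under $x\to-x$. They either lie on the axis or are mirror images of each other. The resulting potentials separate in spherical, prolate spheroidal or oblate spheroidal coordinates, and so have a quadratic third integral \cite{An}.

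\section{CONCLUSIONS}
\label{concl}

We have solved the integrability problem for finite-range potentials in the plane, for integrals of all orders. What has been proved is collected in three theorems.

\medskip

{\bf Theorem 1.} \emph{Let $V\in C_c^\infty(\mathbb R^2)$ be real and not identically zero. In classical mechanics, and in quantum mechanics for any fixed $\hbar\neq0$, the Hamiltonian (\ref{H}) has a nontrivial integral of some order if and only if}
\[
V \ = \ \frac{R(r_1+r_2)}{r_1\,r_2}
\]
\emph{for some function $R$, where $r_1$ and $r_2$ are the distances to two fixed points, possibly equal.}

\medskip

{\bf Theorem 2.} \emph{Let $V$ be such a potential. If the two points coincide, every integral is a polynomial in $H$ and the angular momentum about that point. If they are distinct and placed at $(\pm c,0)$, every integral is a polynomial in $H$ and the second-order integral $X$ of (\ref{X}). In particular, no finite-range potential is superintegrable, and such a potential is quantum integrable exactly when it is classically integrable.}

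\medskip

{\bf Theorem 3.} \emph{Let $V\in C_c^\infty(\mathbb R^3)$ be real, axially symmetric and not identically zero. Suppose that the classical system has a polynomial integral that commutes with $L_z$ and is not a polynomial in $H$ and $L_z$. Then $V$ separates in spherical or spheroidal coordinates, and there is such an integral of order at most two.}

\medskip

The support of an integrable planar potential is thus a union of confocal ellipses or concentric circles, possibly including degenerate ones. For example, two scatterers lying in disjoint discs never admit a nontrivial integral, whatever their profiles and signs.

Compactness of the support is used in an essential way in Section~\ref{edge}. Our proof does not cover potentials that merely decrease rapidly at infinity, nor three-dimensional potentials without axial symmetry.

\section*{Appendix}

Here we prove the local support theorem and the formula (\ref{Volterra}). The use of analytic wave front sets for such questions is due to Boman and Quinto \cite{BQ}.

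Let $\ell_0$ be a supporting line of $\Omega$. It contains a point of $\supp V$. Take that point as the origin and $\ell_0$ as the $x$-axis, with $\Omega\subset\{y\geq0\}$. We call a function \emph{negligible} if its analytic wave front set contains neither of the covectors $\pm dy$ at the origin. We need two facts (Ref.~\onlinecite{Hormander}, Lemma 8.4.17 and Theorem 8.5.6).
\begin{itemize}
\item[(a)] A tempered distribution whose Fourier transform vanishes in a double cone $|\xi|<\varepsilon|\eta|$ is negligible.
\item[(b)] A negligible function that vanishes for $y<0$ near the origin vanishes in a neighbourhood of the origin.
\end{itemize}

Parametrize lines by $y=ax+b$ and put
\[
T(a,b) \ = \ \int V(x,ax+b)\,dx \ = \ \frac{G}{\sqrt{1+a^2}}\ .
\]
For a real smooth function $u$ with compact support in $[-\varepsilon,\varepsilon]\times\mathbb R$, define
\begin{equation}
\mathcal Bu\,(x,y) \ = \ \frac{1}{2\pi^2}\,\mathrm{Re}\int_{-\varepsilon}^{\varepsilon}\!\int\frac{\partial_bu(a,b)}{y+i0-ax-b}\,db\,da\ .
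\tag{A1}
\end{equation}
The Fourier transform of $\mathcal Bu$ at $(-a\eta,\eta)$, $|a|<\varepsilon$, is the Fourier transform of $u(a,\cdot)$ at $\eta$. It vanishes outside the closure of this cone. By the Fourier slice theorem and (a), $V-\mathcal BT$ is negligible.

If $u$ vanishes near $(0,0)$, then $\mathcal Bu$ is negligible. Indeed, for small $\varepsilon_1$ the part of (A1) with $|a|\le\varepsilon_1$ is analytic near the origin, and (a) applies to the rest. So if $G$ vanished near $\ell_0$, then $V$ would be negligible, and by (b) the origin would not belong to $\supp V$. This proves the local support theorem.

Now let $\ell_0$ be the tangent of $\gamma$ at the origin, as in Case II. Solve $\sigma(a,b)=\sigma$ in the form $b=\beta(a,\sigma)$. The function $\beta$ is analytic, and at $(0,0)$ it satisfies $\beta=\beta_a=0$, $\beta_{aa}<0$, $\beta_\sigma>0$. By the Weierstrass preparation theorem
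\begin{equation}
\frac{1}{\sqrt{1+a^2}\,\big(y-ax-\beta(a,\sigma)\big)} \ = \ \frac{w(a;q,\sigma)}{(a-a_0)^2+\Delta}\ .
\tag{A2}
\end{equation}
Here $w>0$ is real analytic, and $a_0$ and $\Delta$ are real analytic functions of $(q,\sigma)$ that vanish at the origin. Setting $a=0$ shows that $\Delta_y>0$ and $\Delta_\sigma<0$ there. Therefore
\[
\Delta \ = \ (\rho(q)-\sigma)\,e(q,\sigma)\ ,\qquad e>0\ ,\qquad\rho_y>0\ ,
\]
with $\rho$ and $e$ analytic.

A nearby line with parameter $\sigma$ passes through $q$ exactly when $\Delta\le0$, and $\Delta=0$ is the envelope of these lines. Hence $\gamma$ is the curve $\rho=0$, the interior of $\Omega$ is given locally by $\rho>0$, and $\rho\le\sigma(\ell)$ on $\ell\cap\Omega$.

Fix $\varepsilon$ so that (A2) is valid for complex $|a|\le2\varepsilon$. Then take $\sigma_0>0$ and a neighbourhood of $q=0$ so small that, for $0\le\sigma\le\sigma_0$, both poles of (A2) lie in $|a|<\varepsilon/2$. Let $\chi(\sigma)$ be a smooth cutoff equal to $1$ near $0$ and to $0$ for $\sigma\geq\sigma_0$, and put $u=\chi\,g/\sqrt{1+a^2}$. By (\ref{g}), $T-u$ vanishes near $(0,0)$. Hence $V-\mathcal Bu$ is negligible.

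In (A1) we change the variable from $b$ to $\sigma$, and then integrate (A2) over $a$. For small $\mathrm{Im}\,y>0$ there is no real pole, and exactly one pole, $a_0+i\sqrt\Delta$, lies in the upper half-plane. Moving the contour to the upper semicircle $|a|=\varepsilon$ gives
\[
\frac{\pi\,w(a_0+i\sqrt\Delta)}{\sqrt\Delta}+\text{analytic} \ = \ \frac{\pi\,w_0(q,\sigma)}{\sqrt\Delta}+\text{analytic}\ .
\]
Here $w_0>0$ is the part of $w(a_0+i\sqrt\Delta)$ that is even in $\sqrt\Delta$, and it is real analytic. The singularity is uniformly integrable in $\sigma$, so we may let $\mathrm{Im}\,y\to0$. The real part of $w_0/\sqrt\Delta$ vanishes where $\Delta<0$. Near the origin, $\mathcal Bu$ therefore differs by an analytic function from
\begin{equation}
\widetilde V(q) \ = \ \int_{-\infty}^{\rho(q)}\frac{g'(\sigma)\,F(q,\sigma)}{\sqrt{\rho(q)-\sigma}}\,d\sigma\ ,\qquad F=\frac{w_0}{2\pi\sqrt e}>0\ .
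\tag{A3}
\end{equation}
The difference $V-\widetilde V$ is negligible and vanishes for $y<0$. By (b), $V=\widetilde V$ near the origin.

It remains to rewrite (A3). Put $F(q,\sigma)=A(q)+(\rho-\sigma)F_1(q,\sigma)$, with $A(q)=F(q,\rho(q))>0$. The first term contributes $A\,f(\rho)$. After an integration by parts, the second contributes
\[
\int_0^\rho\frac{g(\sigma)\,F_2(q,\sigma)}{\sqrt{\rho-\sigma}}\,d\sigma\ ,\qquad F_2=\tfrac12F_1-(\rho-\sigma)\,\partial_\sigma F_1\ .
\]
Abel's inversion formula gives $g(\sigma)=\pi^{-1}\int_0^\sigma f(s)\,(\sigma-s)^{-1/2}\,ds$. In particular, $f$ cannot vanish identically near $0$. Substituting this formula and exchanging the integrals, we obtain (\ref{Volterra}) with the analytic kernel
\[
B(q,s) \ = \ \frac1\pi\int_0^1\frac{F_2\big(q,\,s+t(\rho(q)-s)\big)}{\sqrt{t(1-t)}}\,dt\ .
\]

\begin{thebibliography}{99}

\bibitem{Darboux} G.~Darboux, ``Sur un probl\`eme de m\'ecanique,'' Arch. N\'eerl. Sci. (2) \textbf{6}, 371 (1901).

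\bibitem{WSUF} P.~Winternitz, Ya.~A.~Smorodinsky, M.~Uhl\'i\v{r}, and J.~Fri\v{s}, ``Symmetry groups in classical and quantum mechanics,'' Sov. J. Nucl. Phys. \textbf{4}, 444 (1967).

\bibitem{Drach} J.~Drach, ``Sur l'int\'egration logique des \'equations de la dynamique \`a deux variables,'' C. R. Acad. Sci. Paris \textbf{200}, 22 (1935).

\bibitem{Hietarinta} J.~Hietarinta, ``Direct methods for the search of the second invariant,'' Phys. Rep. \textbf{147}, 87 (1987).

\bibitem{MPW} W.~Miller, Jr., S.~Post, and P.~Winternitz, ``Classical and quantum superintegrability with applications,'' J. Phys. A \textbf{46}, 423001 (2013).

\bibitem{HietarintaQ} J.~Hietarinta, ``Pure quantum integrability,'' Phys. Lett. A \textbf{246}, 97 (1998).

\bibitem{PW} S.~Post and P.~Winternitz, ``General $N$th order integrals of motion in the Euclidean plane,'' J. Phys. A \textbf{48}, 405201 (2015).

\bibitem{BMMT} A.~Bolsinov, V.~S.~Matveev, E.~Miranda, and S.~Tabachnikov, ``Open problems, questions, and challenges in finite-dimensional integrable systems,'' Philos. Trans. R. Soc. A \textbf{376}, 20170430 (2018); arXiv:1804.03737.

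\bibitem{Bolotin} S.~V.~Bolotin, ``Integrable Birkhoff billiards,'' Moscow Univ. Mech. Bull. \textbf{45}(2), 10 (1990).

\bibitem{BM} M.~Bialy and A.~E.~Mironov, ``Angular billiard and algebraic Birkhoff conjecture,'' Adv. Math. \textbf{313}, 102 (2017).

\bibitem{Glutsyuk} A.~Glutsyuk, ``On polynomially integrable Birkhoff billiards on surfaces of constant curvature,'' J. Eur. Math. Soc. \textbf{23}, 995 (2021).

\bibitem{RRT} A.~Rapoport, V.~Rom-Kedar, and D.~Turaev, ``Approximating multi-dimensional Hamiltonian flows by billiards,'' Commun. Math. Phys. \textbf{272}, 567 (2007).

\bibitem{Thompson} G.~Thompson, ``Killing tensors in spaces of constant curvature,'' J. Math. Phys. \textbf{27}, 2693 (1986).

\bibitem{Strichartz} R.~S.~Strichartz, ``Radon inversion---variations on a theme,'' Amer. Math. Monthly \textbf{89}, 377 (1982).

\bibitem{BQ} J.~Boman and E.~T.~Quinto, ``Support theorems for real-analytic Radon transforms,'' Duke Math. J. \textbf{55}, 943 (1987).

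\bibitem{An} J.~An, ``When is an axisymmetric potential separable?,'' arXiv:1307.6933 (2013).

\bibitem{Hormander} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, 2nd ed. (Springer, Berlin, 1990).

\end{thebibliography}

\end{document}
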